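# Flach elements without cusps, and finiteness of torsion in CH² of powers of an elliptic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every elliptic curve $E/\mathbf Q$ and every $n$, we prove that the whole torsion subgroup of $CH^2(E^n)$ is finite. The same holds for modular elliptic curves over Galois number fields of odd degree, and for surfaces dominated by $E\times E$. The main tool is an analogue of the weight two Rankin–Eisenstein classes on compact Shimura curves, which have no modular units.

## 1. Introduction

Bass's finite generation conjecture predicts that $CH^2(Z)_{\rm tors}$ is finite for every smooth projective variety $Z$ over a number field. Colliot-Thélène–Raskind [CTR] and Salberger [Sa] proved this when $H^2(Z,\mathcal O)=0$. Without that hypothesis the analogue over $p$-adic fields is false [AS]. The best results I know over number fields are the following (see [SS, §1]).

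* For $E/\mathbf Q$, Flach [Fl] and Mildenhall [Mi] used modular units to show that curves in the good fibres of a model of $E\times E$ are torsion in its Chow group.
* For semistable $E/\mathbf Q$ and $p\ge5$, the $p$-primary group $CH^2(E\times E)\{p\}$ is finite, by Langer–Saito, Langer and Saito–Sato [LS, La1, SS].
* Similar $p$-primary results hold for CM curves over $\mathbf Q$ at good $p\geq5$ [LR], and for two K3 surfaces [La2, Ot].

All these finiteness theorems omit some primes. To my knowledge, the whole torsion subgroup was not known to be finite for any surface with $p_g>0$ over a number field.

**Theorem 1.** *Let $F/\mathbf Q$ be Galois of odd degree and let $E/F$ be a modular elliptic curve. Then $CH^2(Z)_{\rm tors}$ is finite if $Z=E^n$, or if $Z$ is a smooth projective surface admitting a dominant rational map from $E\times E$ over $F$.*

Modularity holds for every $E/\mathbf Q$ over every such $F$, by [BCDT], Feit–Thompson and solvable base change. It also holds for every elliptic curve over a cyclic cubic field [DNS]. The Kummer K3 surface of $E\times E$ is an admissible $Z$.

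More generally, let $F$ be totally real, put $X=E\times E$, and assume:

**(H)** *Either $[F:\mathbf Q]$ is odd and $E$ is modular, or $j(E)\notin\mathcal O_F$.*

Call a finite place $v$ *exceptional* if $G_{F_v}$ acts on $V_\ell E$ by scalars, for $v\nmid\ell$. The order $q_v$ of the residue field is then a square (§2). So Theorem 1 follows from part (b) below.

For a finite set $S$ of finite places containing the bad ones, let $\mathcal X/\mathcal O_{F,S}$ be the abelian scheme extending $X$, with closed fibres $X_v$.

**Theorem 2.** *Assume* (H).

(a) *For every $v\notin S$, the graph of Frobenius in $X_v$ is torsion in $CH^2(\mathcal X)$. If $v$ is not exceptional, $\operatorname{Pic}(X_v)$ has finite image in $CH^2(\mathcal X)$.*

*Suppose moreover that no place is exceptional. Then:*

(b) *$CH^2(Z)_{\rm tors}$ is finite for $Z=E^n$ and for smooth projective surfaces $Z$ dominated by $X$ over $F$.*

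(c) *For every prime $p$, the regulator $CH^2(X,1)\otimes\mathbf Q_p\to H^1(F,H^2(\bar X,\mathbf Q_p(2)))$ has image $H^1_g$, as conjectured by Bloch and Kato* [BK2, Conj. 5.3].

I do not prove (b) or (c) in the presence of exceptional places.

**Method.** The Rankin–Eisenstein classes of Kings–Loeffler–Zerbes [KLZ], which go back to Beilinson, are push-forwards of Eisenstein classes from a modular curve to its square. In weight two the Eisenstein class is a modular unit. We push forward instead the function $s_1^*\eta/s_2^*\eta$, where $\eta$ is any rational differential on a Shimura curve and $(s_1,s_2)$ is a Hecke correspondence. This is not a unit, but the Hecke relation cancels its divisor on $E\times E$. Its boundary is governed by the differents of the $s_i$, and can be computed at bad places too.

As in [KLZ], we use Lieberman's projector, and syntomic cohomology at $p$. The reciprocity argument is Flach's, and Lemma 7 adapts the method of [LS]. Qiu [Qi] has used étale Hecke correspondences and the canonical class to prove the vanishing of certain zero-cycles. Rational vanishing of adjoint Selmer groups is already known very generally [NT]; what is needed here is algebraic cycles, and uniformity in $p$.

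## 2. Local invariants and boundary maps

### The projector

Let $\Gamma=\mu_2^2\rtimes\mathfrak S_2$ act on $X$. Let $\varepsilon$ be the character equal to $-1$ on $(-1,1)$, on $(1,-1)$ and on the swap. Put $\mathsf e=\sum_g\varepsilon(g)g^*$, so that $\mathsf e^2=8\mathsf e$. By the Künneth formula, $\mathsf e$ kills $H^i(\bar X,\mathbf Z_p)$ for $i\neq2$. After inverting $2$, it cuts out $\operatorname{Sym}^2H^1(\bar E)$.

For an elliptic curve $E_0$ over any field,
$$\operatorname{Pic}(E_0\times E_0)=\operatorname{Pic}(E_0)^2\oplus\operatorname{End}(E_0),$$
where the last summand consists of the classes trivial on both axes. The last component $\alpha$ of a divisor is the endomorphism it induces as a correspondence. The operator $\mathsf e$ kills $\operatorname{Pic}(E_0)^2$ and sends $\alpha$ to $4(\alpha-\alpha^\dagger)$, where $\dagger$ denotes the dual.

### The numbers $r_v$

Suppose $E$ has potentially good reduction at $v$, with geometric special fibre $\bar E_v$. By [ST], an element of the Weil group of degree $n\ge0$ acts on $T_\ell E$ through a purely inseparable endomorphism of $\bar E_v$ of degree $q_v^n$, independent of $\ell$. These endomorphisms generate a subalgebra $R_v\subset\operatorname{End}(\bar E_v)_{\mathbf Q}$.

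Let $\Lambda_v$ be the space of trace zero elements of $\operatorname{End}(\bar E_v)_{\mathbf Q}$ commuting with $R_v$, or equivalently fixed by $G_{F_v}$. Put $r_v=\dim\Lambda_v$. Then $r_v=3,1,0$ according as $R_v$ is $\mathbf Q$, an imaginary quadratic field, or a quaternion algebra. The first case is the exceptional one; there $q_v$ is a square and $\bar E_v$ is supersingular.

At potentially multiplicative places put $\Lambda_v=0$ and $r_v=0$. We write $h^i=\dim H^i$.

**Lemma 3.** *If $v\nmid p$, then $h^0(F_v,\operatorname{ad}^0V_pE)=r_v$. For fixed $v$ and almost all $p$, also $h^0(F_v,\operatorname{ad}^0E[p])=r_v$. If $v\mid p$, then $\dim D_{\rm cris}(\operatorname{ad}^0V_pE)^{\varphi=1}=r_v$.*

*Proof.* In the potentially good case with $v\nmid p$, the commutant of $R_v$ in $\operatorname{End}(V_pE)$ has dimension $r_v+1$. The same holds mod $p$ once $p$ is odd and prime to the discriminant of the order generated by the above endomorphisms. For $v\mid p$, the space $D_{\rm cris}(\operatorname{End}V_pE)^{\varphi=1}$ consists of the Galois-invariant endomorphisms of the isocrystal of $\bar E_v$. That isocrystal has endomorphism algebra $\operatorname{End}(\bar E_v)\otimes\mathbf Q_p$.

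In the other case $E$ is a quadratic twist of a Tate curve. The trace zero commutant of the monodromy operator is the line it spans, and Frobenius acts on this line as on a Tate twist. This remains valid mod $p$ for odd $p\nmid q_v(q_v-1)\operatorname{ord}_vj(E)$. ∎

### Boundaries

An element of $CH^2(X,1)$ is represented by a sum of pairs (curve, nonzero rational function) whose divisors add up to zero. There is an exact localization sequence
$$CH^2(\mathcal X,1)\to CH^2(X,1)\xrightarrow{\partial}\bigoplus_{v\notin S}\operatorname{Pic}(X_v)\to CH^2(\mathcal X)\to CH^2(X)\to0,\tag{1}$$
where $\partial$ takes the vertical parts of these divisors.

Let $E$ have good reduction over a finite extension $L/F_v$. For $\xi\in CH^2(X_L,1)$, let $\alpha$ be the endomorphism component of $\partial\xi$, and put
$$b(\xi)=(\alpha-\alpha^\dagger)/e(L/F_v).$$
This is Galois equivariant and compatible with enlarging $L$. It therefore defines a map
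$$b_v:CH^2(X,1)\to\Lambda_v$$
with values in a lattice. Put $b_v=0$ at potentially multiplicative places. Then
$$b_v\circ g^*=\varepsilon(g)b_v,\qquad\text{and}\qquad\partial_v(\mathsf e\xi)=4b_v(\xi)\ \text{ for good }v.\tag{2}$$

## 3. The construction

Call $(F,E)$ *parametrised* if $F\ne\mathbf Q$, $E$ is modular, and (H) holds. Assume this throughout §3.

Choose a quaternion algebra $B/F$ split at exactly one real place. If $[F:\mathbf Q]$ is odd, take it split at all finite places. Otherwise let it ramify at exactly one finite place, which we take to be potentially multiplicative.

Let $Y=Y_U$ be the projective Shimura curve over $F$ of a principal congruence level $U$, small enough that its Fuchsian groups act freely. Its geometric components have a common genus $g\geq2$. Let $w$ be a good place of $E$ with $U_w$ maximal, and let $C$ be the curve with additional $U_0(w)$-level. The degeneracy maps $s_1,s_2:C\to Y$ are étale of degree $\delta=q_w+1$.

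We use three standard facts.

**(S1)** For small enough $U$ there is a nonzero homomorphism $\psi:\operatorname{Jac}(Y)\to E$ over $F$. One may keep $U$ maximal at any given good place. The centre acts trivially on $\psi$, and both $T_w$ and its transpose act on it by $a=a_w(E)$. (Jacquet–Langlands, [Ca2] and Faltings; see [YZZ, §3.2].)

**(S2)** Let $B$ split at $v$, and fix $U_v$. For sufficiently small $U^v$, the curves $Y_{U_vU^v}$ have regular projective models over $\mathcal O_{F_v}$. The prime-to-$v$ Hecke maps between them extend to finite étale maps. ([Ca1].)

**(S3)** For sufficiently small $U^w$, the model of $Y$ at $w$ is smooth, and $C$ has a regular model on which both $s_i$ are finite flat. Its special fibre is reduced and is a union $Z_1\cup Z_2$. The map $s_i$ identifies $Z_i$ with the special fibre of $Y$. On $Z_i$ one has $s_{3-i}=\mathrm{Frob}_{q_w}\circ s_i$, up to the action of a central element. ([Ca1, §10], [Ja].)

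Define a nonconstant morphism $\Phi:Y\to E$ by $\Phi(y)=\psi((2g-2)[y]-K_y)$, where $K_y$ is the canonical class of the geometric component containing $y$. It is invariant under the centre.

Since the $s_i$ are étale, $T_w$ sends a canonical class to $\delta$ times a canonical class. Hence (S1) gives $\sum_{s_1(c)=y}\Phi(s_2c)=a\Phi(y)$. Thus for every point $y$ of $Y$ we have a linear equivalence on $E$, over the residue field of $y$:
$$(\Phi s_2)_*s_1^*[y]\ \sim\ a[\Phi(y)]+(\delta-a)[0].\tag{3}$$
The same holds with $s_1$ and $s_2$ exchanged.

Let $\pi_w$ be the Frobenius endomorphism of the reduction $E_w$.

**Proposition 4.** *There is $\xi_w\in CH^2(X,1)$ such that $b_v(\xi_w)=0$ for all finite $v\ne w$, and*
$$b_w(\xi_w)=c_w(\pi_w^\dagger-\pi_w),\qquad c_w\in\mathbf Z,\quad0<c_w\le2[F:\mathbf Q]\deg\Phi .$$

*Proof.* **Step 1: the cycle.** Choose a rational differential $\eta$ on $Y$, nonzero on each component. Put
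$$D=\operatorname{div}\eta,\qquad u=s_1^*\eta/s_2^*\eta,\qquad f=(\Phi s_1,\Phi s_2):C\to X.$$
Étaleness gives $\operatorname{div}u=s_1^*D-s_2^*D$.

Write $\equiv$ for equality of zero-cycles modulo divisors of functions on fibres of the two projections $X\to E$. Let $\Delta$ be the diagonal of $E$, and put $D'=\Phi_*D$. Applying (3) at the points of $D$ gives
$$f_*s_1^*D\equiv a\Delta_*D'+(\delta-a)(D'\times0),\qquad f_*s_2^*D\equiv a\Delta_*D'+(\delta-a)(0\times D').$$
The divisor $(\Phi s_2)_*\operatorname{div}u$ is principal. By (3), this says that $(\delta-a)D'\sim(\delta-a)\deg(D')[0]$. Using this relation on both axes, we obtain $f_*\operatorname{div}u\equiv0$.

We can therefore add functions on fibres of the projections to $f_*(C,u)$ and obtain an element $\xi_w\in CH^2(X,1)$. The boundaries of the added terms lie in fibres of the projections, so their endomorphism components vanish. Only $f_*(C,u)$ contributes to $b_v$.

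**Step 2: shrinking the level.** Fix a potentially good place $v$. Then $B$ splits at $v$. Let $Y'\to Y$ be a covering of degree $n$ obtained by shrinking $U^v$, and pull back $\eta$ and $\Phi$ to it.

If $v=w$, replace $C$ by the corresponding curve over $Y'$. This multiplies both $f_*(C,u)$ and $\deg\Phi$ by $n$.

If $v\ne w$, replace $C$ by $Y'\times_YC\times_YY'$, a disjoint union of prime-to-$v$ Hecke correspondences. This multiplies $f_*(C,u)$ by $n^2$, and (3) holds with $(na,n\delta)$ in place of $(a,\delta)$.

As $\Lambda_v$ is torsion-free, we may thus assume that (S2) or (S3) applies. The integrality of $c_w$, which is not evidently preserved by this step, is treated at the end.

Let $\mathcal D$ be the divisor of $\eta$ as a rational section of the relative dualizing sheaf of the model of $Y$. Let $\mathcal R_i$ be the divisor of the different of $s_i$. On the model of $C$,
$$\operatorname{div}u=s_1^*\mathcal D-s_2^*\mathcal D+\mathcal R_1-\mathcal R_2.\tag{4}$$

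**Step 3: the divisors $s_i^*\mathcal D$ contribute scalars.** Choose $L/F_v$ over which $E$ has good reduction. Choose normal proper models of $Y_L$ and $C_L$, dominating the base changes of the given ones, on which $\Phi,s_1,s_2$ extend. Pull back the identity (4) of Cartier divisors to them.

A vertical component $Z$ contracted by $s_1$ maps under $f$ into a fibre of the first projection, so it contributes nothing. The rest of the vertical part of $s_1^*\mathcal D$ is a linear combination of the cycles
$$\sum_{Z\to T}e(Z/T)[Z],$$
where $T$ runs over the components of the special fibre of the model of $Y_L$.

The map $s_1$ is finite flat over the generic point of $T$, so (3) specializes to that point. Consequently $f_*$ of the displayed cycle induces multiplication by the integer $a\deg(\Phi|_T)$. This contributes zero to $\alpha-\alpha^\dagger$. The argument for $s_2$ is symmetric.

**Step 4: the differents.** If $v\ne w$, then $\mathcal R_i=0$ by (S2). So $b_v(\xi_w)=0$.

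Let $v=w$. By (S3), $\mathcal R_1$ is supported on $Z_2$ and $\mathcal R_2$ on $Z_1$. At each generic point of the support, the extension of completed local rings has degree $q_w$, ramification index one, and purely inseparable residue extension.

Its different exponent $m$ is positive, because the extension is not étale. All traces are divisible by the $m$-th power of a uniformizer, and $\operatorname{Tr}(1)=q_w$. Therefore
$$1\le m\le\operatorname{ord}_w(q_w)\le[F:\mathbf Q].$$

The map $\Phi$ extends to the smooth model by the Néron property, and commutes with Frobenius on the special fibre. Let $T$ be a component of that fibre. Its copy in $Z_1$ pushes forward to $\deg(\Phi|_T)$ times the graph of $\pi_w$. Its copy in $Z_2$ pushes forward to the same multiple of the transposed graph. If $m_{T,1},m_{T,2}$ are the two different exponents, we get
$$b_w(\xi_w)=c_w(\pi_w^\dagger-\pi_w),\qquad c_w=\sum_T(m_{T,1}+m_{T,2})\deg(\Phi|_T).$$

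The prime-to-$w$ Hecke maps are étale, commute with the $s_i$, and act transitively on components in the tower. So $m_{T,i}=m_i$ is independent of $T$, and $c_w=(m_1+m_2)\deg\Phi$. This formula is preserved by division by $n$, so it holds at the original level. ∎

## 4. Cycles at all non-exceptional places

From now on assume only (H). We use two known results. First, modularity of elliptic curves is preserved by quadratic twist, and by solvable Galois base change and descent between totally real fields (Langlands). Second, a non-CM elliptic curve becomes modular over some totally real Galois extension (Taylor; see [BLGGT, §5.4]).

It follows that for each finite $v$ there are a totally real $F_0/F$ over which $E$ is modular, and a place $v_0\mid v$ with $F_{0,v_0}=F_v$. In the first case of (H), take $F_0=F$. In the second, take a decomposition field of $v$ in the Galois extension just mentioned; decomposition groups are solvable.

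For any totally real cubic extension $F'/F_0$, the pair $(F',E)$ is parametrised, as one sees by passing through the Galois closure of $F'/F_0$. The same holds for every quadratic twist of $E_{F'}$.

**Proposition 5.** *If $r_v=1$, there is $\xi\in CH^2(X,1)$ with $b_v(\xi)\ne0$ and $b_{v'}(\xi)=0$ for all $v'\ne v$.*

*Proof.* The Weil group acts through a character $\chi:F_v^\times\to R_v^\times$, and $\nu=\chi/\bar\chi$ is nontrivial. The group $\nu(\mathcal O_{F_v}^\times)$ consists of squares of roots of unity in $R_v$, so its order is at most $3$. Uniformizers generate $F_v^\times$, so some uniformizer $\varpi$ has $\nu(\varpi)\ne1$.

Let $K/F_v$ be the abelian extension with norm group $\varpi^{\mathbf Z}\times\ker(\nu|_{\mathcal O_{F_v}^\times})$. It has degree at most $3$. Over $K$, inertia acts by $\pm1$ and Frobenius acts by $\pm\chi(\varpi)\notin\mathbf Q$.

By weak approximation, choose a totally real cubic $F'/F_0$ with a place $w\mid v_0$ such that $F'_w=K$. Choose a quadratic twist $E'$ of $E_{F'}$ with good reduction at $w$. Take $\xi_w$ from Proposition 4 for $(F',E')$. Pull it back to the field $F''$, of degree at most two over $F'$, over which the twist becomes trivial. Let $\xi$ be its norm to $F$.

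For any potentially good $v'$,
$$b_{v'}(\xi)=\sum_{\iota:F''\to\bar F_{v'}}b(\iota\xi_w),$$
the sum running over $F$-embeddings. A term vanishes unless $\iota$ induces $w$.

One embedding inducing $w$ contributes a nonzero multiple of $\chi(\varpi)-\bar\chi(\varpi)\in\Lambda_v$. The others are obtained from it by $G_{F_v}$ and $\operatorname{Gal}(F''/F')$. The first group fixes $\Lambda_v$. The second acts on the cycle through $(-1,-1)\in\ker\varepsilon$. So all these terms are equal, and their sum is nonzero. ∎

**Proof of Theorem 2(a).** The fibre $X_v$ is torsion in $\operatorname{Pic}(\mathcal X)$, because the class group is finite. Hence divisor classes restricted from $\mathcal X$ push forward to torsion in $CH^2(\mathcal X)$. As $\operatorname{Pic}^0(E_v)$ is finite, this handles $\operatorname{Pic}(E_v)^2\oplus\mathbf Z\cdot\mathrm{id}$.

If $v$ is exceptional, that subgroup contains the graph of Frobenius. Otherwise $\operatorname{End}(E_v)_{\mathbf Q}=\mathbf Q\oplus\Lambda_v$ and $r_v=1$. Apply (1) and (2) to $\mathsf e\xi$, with $\xi$ from Proposition 5. The finitely generated group $\operatorname{Pic}(X_v)$ then has torsion image. ∎

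## 5. Local bounds at $p$

Let $(k,V)$ be $(\mathbf Q_p,V_pE)$, or $(\mathbf F_p,E[p])$ with $p$ odd. Put $A=\operatorname{ad}^0V$ and
$$W=\mathsf eH^2(\bar X,k(2))=\operatorname{Sym}^2V=A(1).$$
The trace form identifies $W^*(1)$ with $A$.

Fix $v\mid p$, and put $K=F_v$ and $d_v=[K:\mathbf Q_p]$. By Hochschild–Serre, $\mathsf eH^3(X_K,k(2))=H^1(K,W)$.

A class with finite coefficients is *generically trivial* if it vanishes over the function field. A class with $\mathbf Q_p$-coefficients is generically trivial if some nonzero multiple of it is a compatible system of generically trivial classes mod $p^n$.

**Lemma 6.** *Let $k=\mathbf Q_p$, with $p$ and the reduction type arbitrary. Generically trivial classes in $H^1(K,W)$ lie in $H^1_g(K,W)$, and*
$$\dim H^1_g(K,W)=h^0(K,W)+2d_v+r_v.$$

*Proof.* By [BK2, Prop. 3.8, Cor. 3.8.4], we have $\dim H^1_f=h^0+2d_v$ and $\dim H^1_g/H^1_f=\dim D_{\rm cris}(A)^{\varphi=1}$. With Lemma 3 this gives the formula.

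For the inclusion we may enlarge $K$, so assume that the reduction is good or split multiplicative. Let $R$ be the local ring of the Néron model of $X$ at the generic point of the identity component of its special fibre. Then $\bar R=R\otimes\mathcal O_{\bar K}$ is a valuation ring of $\bar K(X)$, and every nonzero function is a constant times a unit.

Let $\omega_1,\omega_2$ be the pull-backs of a Néron differential $\omega$. The Merkurjev–Suslin theorem gives $G_K$-equivariant maps
$$H^2(\bar K(X),\mu_{p^n}^{\otimes2})=K_2(\bar K(X))/p^n\to\bar R/p^n,\qquad\{x,y\}\mapsto\frac{d\log x\wedge d\log y}{\omega_1\wedge\omega_2}.\tag{5}$$

We claim that on $H^2(\bar X,\mu_{p^n}^{\otimes2})$ these maps take values in the constants $\mathcal O_{\bar K}/p^n$, and that their limit
$$\theta:H^2(\bar X,\mathbf Z_p(2))\to\mathcal O_{\mathbf C_p}$$
is nonzero. Since $H^2=\bigwedge^2H^1$, it suffices to check the analogous claim for $d\log$ on $H^1(\bar E,\mu_{p^n})$.

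* For good reduction, this map sends a character $\lambda:E[p^n]\to\mu_{p^n}$ of the finite flat group scheme to $\pm\lambda^*(dT/T)$. Its limit is the Hodge–Tate map, which is nonzero [Co, Ta].
* For a Tate curve with coordinate $z$, a function with divisor divisible by $p^n$ has the form $cz^ih^{p^n}$, where $h$ is a quotient of theta functions. Every $i$ mod $p^n$ occurs. The Gauss norm of $zh'/h$ is at most $1$, so the logarithmic derivative is $i\,dz/z$ mod $p^n$.

This proves the claim. As $\Gamma$ acts on $\omega_1\wedge\omega_2$ by $\varepsilon$, the map $\theta$ is nonzero on $W$.

Now let $(x_n)$ be a compatible system of generically trivial classes in the image of $\mathsf e$. It defines $x\in H^1(K,H^2(\bar X,\mathbf Z_p(2)))$. By functoriality of Hochschild–Serre and (5), the image of $x$ in $H^1(K,\bar R/p^n)$ vanishes.

The ring $\mathcal O_K/p^n$ is self-injective, so its inclusion in $R/p^n$ splits linearly. Tensoring with $\mathcal O_{\bar K}$ gives an equivariant splitting. Hence $\theta_*x$ vanishes in $H^1(K,\mathcal O_{\mathbf C_p}/p^n)$ for every $n$.

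A cocycle representing $\theta_*x$ is therefore a uniform limit of coboundaries. Tate [Ta] shows that $H^1(K,\mathbf C_p)$ is finite-dimensional. So the coboundaries form a closed subspace, by the open mapping theorem. Thus $\theta_*x=0$ in $H^1(K,\mathbf C_p)$.

Finally, $W\otimes\mathbf C_p=\mathbf C_p\oplus\mathbf C_p(1)\oplus\mathbf C_p(2)$, and $\theta$ is a nonzero multiple of the first projection. The twists $\mathbf C_p(i)$ with $i\ne0$ have no $H^0$ or $H^1$ [Ta]. Hence $x$ vanishes in $H^1(K,W\otimes\mathbf C_p)$.

The graded pieces of $W\otimes\operatorname{Fil}^1B_{\rm dR}$ involve only positive twists. So $x$ also vanishes in $H^1(K,W\otimes B_{\rm dR}^+)$, and $x\in H^1_g$. ∎

**Lemma 7.** *Let $k=\mathbf F_p$ with $p\ge5$. Suppose that $K/\mathbf Q_p$ is unramified and that $E$ has good reduction at $v$. The generically trivial classes in $H^1(K,W)$ form a space of dimension at most $h^0(K,W)+2d_v+r_v$.*

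*Proof.* Let $i$ and $j$ be the inclusions of the special and generic fibres in the smooth model. Put $\mathcal K=i^*Rj_*\mu_p^{\otimes2}$. By proper base change, $H^*(X_v,\mathcal K)=H^*(X_K,\mu_p^{\otimes2})$. We use two results.

* Over $K(\mu_p)$, the sheaf $\mathcal H^3(\mathcal K)$ has a finite filtration whose graded pieces embed in vector bundles [BK1, Cor. 1.4.1]. Since $[K(\mu_p):K]$ is prime to $p$, sections of $\mathcal H^3(\mathcal K)$ are therefore determined by their generic stalks.
* There is a functorial distinguished triangle $\mathcal S\to\tau_{\le2}\mathcal K\to\Omega^1_{X_v,\log}[-2]$, where $\mathcal S$ is the mod $p$ syntomic complex of weight two [Ku]. Its cohomology is that of the mapping fibre of $1-\varphi_2:R\Gamma(X_v,\Omega^{\ge2})\to R\Gamma(X_v,\Omega^\bullet)$, where $\varphi_2$ is the divided Frobenius.

The group $H^3(\tau_{\le2}\mathcal K)$ is the kernel of $H^3(\mathcal K)\to H^0(\mathcal H^3\mathcal K)$, both on $X_v$ and at its generic point. So a generically trivial class lies in $H^3(X_v,\tau_{\le2}\mathcal K)$, and vanishes there on restriction to the generic point.

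Its image in $H^1(X_v,\Omega^1_{\log})$ then lies in $\operatorname{Pic}(X_v)/p$. Indeed, the quotient by this subgroup is $\operatorname{Br}(X_v)[p]$, which injects into the Brauer group of the function field. We have $\dim\mathsf e(\operatorname{Pic}(X_v)/p)=r_v$.

It remains to bound $\mathsf eH^3(\mathcal S)$. Since $\mathsf eH^1_{\rm dR}=0$ and $\mathsf eH^1(\Omega^2)=0$, there is an exact sequence
$$0\to\mathsf eH^2(\mathcal S)\to\mathsf eH^0(X_v,\Omega^2)\to\mathsf eH^2_{\rm dR}(X_v)\to\mathsf eH^3(\mathcal S)\to0.$$
The middle terms have $\mathbf F_p$-dimensions $d_v$ and $3d_v$. By the triangle, the first term injects into $\mathsf eH^2(X_K,\mu_p^{\otimes2})=H^0(K,W)$. Hence $\dim\mathsf eH^3(\mathcal S)\le h^0(K,W)+2d_v$. ∎

## 6. The global bound

Fix, independently of $p$, a finite totally real $F'/F$ with $(F',E)$ parametrised. Fix also a level $U$ and a map $\Phi$ over $F'$. We treat two cases together.

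**Case I.** Here $k=\mathbf Q_p$ with $p$ arbitrary, and $S$ is any finite set containing the bad and the $p$-adic places.

**Case II.** Here $k=\mathbf F_p$, and $S$ consists exactly of the bad and the $p$-adic places. We take $p$ so large that:

* $p>2[F':\mathbf Q]\deg\Phi$;
* Lemma 7 applies at all $v\mid p$;
* $h^0(F_v,A)=r_v$ at all bad $v$;
* $H^0(F,W)=0$;
* $V$ is absolutely irreducible over $F'$.

The last two conditions hold in Case I, and for almost all $p$ in Case II. For the first of them, the Frobenius at a fixed good place has no eigenvalue $1$ on $\operatorname{Sym}^2V_\ell E$. For the second, $\operatorname{End}_{F'}(E)=\mathbf Z$ because $F'$ is real. Irreducibility then follows from Shafarevich's theorem [Se, IV.2.1], and it is absolute because complex conjugation has eigenvalues $1$ and $-1$.

For $v\in S$ define $L_v\subset H^1(F_v,W)$ as follows. If $v\nmid p$, take the whole space. If $v\mid p$, take $H^1_g$ in Case I and the generically trivial classes in Case II. Each $L_v$ contains all generically trivial classes.

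The local Euler characteristic formula, local duality and Lemmas 3, 6 and 7 give
$$\dim L_v-h^0(F_v,W)\le\begin{cases}r_v&v\nmid p,\\ r_v+2d_v&v\mid p.\end{cases}\tag{6}$$
Let $\mathrm{Sel}\subset H^1(G_{F,S},W)$ be the subspace defined by the $L_v$. Put $r(S)=\sum_{v\in S}r_v$.

**Proposition 8.** $\dim\mathrm{Sel}\le r(S)$.

*Proof.* Let $\mathrm{Sel}^*\subset H^1(G_{F,S},A)$ be defined by the conditions $L_v^\perp$. The Greenberg–Wiles formula (a consequence of Poitou–Tate duality; see [DDT, §2.3]) says
$$\dim\mathrm{Sel}-\dim\mathrm{Sel}^*=h^0(F,W)-h^0(F,A)+\sum_{v\in S}\bigl(\dim L_v-h^0(F_v,W)\bigr)-\sum_{v\mid\infty}h^0(F_v,W).$$
Each real place has $h^0(F_v,W)=2$, and $\sum_{v\mid p}d_v=[F:\mathbf Q]$. By (6), the right side is at most $r(S)$. It remains to prove that $\mathrm{Sel}^*=0$.

Let $\kappa$ be a cocycle representing a class in $\mathrm{Sel}^*$. Let $w$ be a place of $F'$, not above $S$, with $U_w$ maximal. By Proposition 4, (1) and (2), the element $\mathsf e\xi_w$ extends to the model over $\mathcal O_{F',S\cup\{w\}}$.

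Its étale class $x_w\in H^1(F',W)$ is therefore unramified outside $S\cup\{w\}$, and it is generically trivial. The motivic and étale localization sequences are compatible. So the residue of $x_w$ at $w$ is
$$\pm4c_w(\pi_w^\dagger-\pi_w)=\pm4c_w(a_w-2\pi_w)\in W(-1)=A.$$

The local Tate pairings of $x_w$ with $\kappa|_{G_{F'}}$ sum to zero. At a place above $v\in S$ the pairing vanishes, since corestriction preserves generic triviality and $\kappa_v\in L_v^\perp$. At the other finite places different from $w$, both classes are unramified. The infinite places contribute nothing. So the pairing at $w$ vanishes too.

Up to sign, that pairing is the trace pairing of the residue with $\kappa(\mathrm{Frob}_w)$. Let $\rho$ denote the representation on $V$, so that $\rho(\mathrm{Frob}_w)=\pi_w$. Since $\kappa$ has trace zero and $8c_w\ne0$ in $k$, we obtain
$$\operatorname{tr}\bigl(\kappa(\mathrm{Frob}_w)\rho(\mathrm{Frob}_w)\bigr)=0.$$

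By Chebotarev, the representation $\tilde\rho=(1+t\kappa)\rho$ of $G_{F'}$ over $k[t]/(t^2)$ has the same trace as $\rho$. We conclude by a standard argument of Carayol and Serre.

By absolute irreducibility, $\rho:k[G_{F'}]\to M_2(k)$ is onto. If $\rho(y)=0$, then $\tilde\rho(y)=tN$ with $\operatorname{tr}(N\rho(\sigma))=0$ for all $\sigma$, so $N=0$. Thus $\tilde\rho$ factors through $M_2(k)$, whose derivations are inner. Hence $\kappa|_{G_{F'}}$ is a coboundary in $\operatorname{End}V=k\oplus A$, and so in $A$. As $[F':F]$ is invertible in $k$, the class of $\kappa$ is zero. ∎

## 7. Proof of Theorem 2(b) and (c)

Assume that no place is exceptional.

### Comparing dimensions

Put $M=CH^2(\mathcal X,1)$ and $N_n=H^3_{\rm mot}(\mathcal X,\mathbf Z/p^n(2))$. There are exact sequences
$$0\to M/p^n\to N_n\to CH^2(\mathcal X)[p^n]\to0.\tag{7}$$
By the Merkurjev–Suslin theorem, in its form over Dedekind rings [Ge, Thm. 1.2], the group $N_n$ injects into $H^3_{\text{ét}}(\mathcal X,\mu_{p^n}^{\otimes2})$. Its elements are generically trivial. This étale group is finite, so $CH^2(\mathcal X)\{p\}$ is cofinitely generated.

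In Case II take $n=1$ in (7). In Case I take the inverse limit and invert $p$. Applying $\mathsf e$ gives an exact sequence of $k$-vector spaces
$$0\to\mathcal M\to\mathcal N\to\mathcal T\to0.$$
We have $\mathsf eH^3(\mathcal X,k(2))=H^1(G_{F,S},W)$, so $\mathcal N\subset\mathrm{Sel}$.

For each $v\in S$ with $r_v=1$, take $\xi$ from Proposition 5. By (1) and (2), $\mathsf e\xi$ lifts to $M$. Hence $(b_v)_{v\in S}$ maps $M$ onto a free abelian group of rank $r(S)$, on which $\Gamma$ acts by $\varepsilon$. The map remains surjective modulo $p^n$. Together with Proposition 8, this gives
$$r(S)\le\dim\mathcal M\le\dim\mathcal N\le\dim\mathrm{Sel}\le r(S).$$
Therefore
$$\mathcal M=\mathrm{Sel},\qquad\mathcal T=0.\tag{8}$$

### Part (c)

In Case I the image of $M$ spans $\mathcal M$. Letting $S$ grow in (8) proves (c) for the summand $W$.

The complementary summand is $\mathbf Q_p(1)^3$, coming from the two axes and the diagonal. There the regulator is computed by intersecting with these divisors and pushing forward to $CH^1(F,1)=F^\times$. We have $H^1_g(F,\mathbf Q_p(1))=F^\times\otimes\mathbf Q_p$, and constant functions on the three curves supply all such classes. This proves (c).

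### Part (b) for $X$

By (8), the group $\mathsf e\,CH^2(\mathcal X)\{p\}$ is finite in Case I and zero in Case II. By part (a) and (1), the kernel of $CH^2(\mathcal X)\to CH^2(X)$ is torsion. So this map is surjective on $p$-primary torsion.

Put $T=CH^2(X)_{\rm tors}$. It follows that each $T\{p\}$ is cofinitely generated, and that $\mathsf eT$ is finite.

Let $\sigma$ be one of the three generating involutions of $\Gamma$. The quotient $X/\sigma$ is $\mathbf P^1\times E$, $E\times\mathbf P^1$ or $\operatorname{Sym}^2E$. Each is a projective bundle over $E$, so its $CH^2$ is finitely generated by Mordell–Weil. The operator $1+\sigma$ factors through this group, so $(1+\sigma)T$ is finite.

Thus the subgroup $T'\subset T$ on which all three involutions act by $-1$ has finite index. On $T'$ we have $\mathsf e=8$. Both $8T'$ and $T'[8]$ are finite. Hence $T$ is finite.

### Part (b) for $E^n$

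The origin gives a decomposition $h(E)=\mathbf 1\oplus h^1\oplus\mathbf L$ of integral Chow motives. So $CH^2(E^n)$ is a finite sum of groups $CH^{2-i}((h^1)^{\otimes j})$.

For $i\ge1$ these groups are finitely generated. For $i=0$ and $j\le2$ they are summands of $CH^2(X)$.

For $i=0$ and $j\ge3$, the analogue of (7) over $F$ shows that the torsion is a subquotient of the corresponding summand of $H^3_{\text{ét}}(E^j,\mathbf Q/\mathbf Z(2))$. By Hochschild–Serre, that summand vanishes for $j>3$. For $j=3$ it is
$$H^0\bigl(F,H^1(\bar E,\hat{\mathbf Z})^{\otimes3}\otimes\mathbf Q/\mathbf Z(2)\bigr).$$
This is finite, by the Weil bounds at two good places of different residue characteristics.

### Part (b) for dominated surfaces

Blow up closed points of $X$ to obtain a surjective morphism $X'\to Z$, of degree $m$ say. Since $CH^2(X')=CH^2(X)$, the group $m\,CH^2(Z)_{\rm tors}$ is finite. It remains to show that $CH^2(Z)\{p\}$ is cofinitely generated for $p\mid m$.

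Enlarge $S$ so that $m$ is invertible, the blow-ups spread out along finite étale centres, and $X'\to Z$ extends to a surjection $\mathcal X'\to\mathcal Z$ of smooth projective $\mathcal O_{F,S}$-schemes.

Every curve in a closed fibre of $\mathcal X'$ is torsion in $CH^2(\mathcal X')$. This follows from part (a) for classes pulled back from $\mathcal X$, and from the finiteness of class groups for the exceptional curves of the blow-ups. Every curve in a closed fibre of $\mathcal Z$ is the image of such a curve, so it is torsion as well.

Hence $CH^2(\mathcal Z)\{p\}\to CH^2(Z)\{p\}$ is onto. Its source is cofinitely generated, by (7) for $\mathcal Z$. This completes the proof of Theorem 2, and so of Theorem 1. ∎

## References

[AS] M. Asakura, S. Saito, *Surfaces over a p-adic field with infinite torsion in the Chow group of 0-cycles*, Algebra Number Theory 1 (2007).

[BCDT] C. Breuil, B. Conrad, F. Diamond, R. Taylor, *On the modularity of elliptic curves over Q*, J. Amer. Math. Soc. 14 (2001).

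[BK1] S. Bloch, K. Kato, *p-adic étale cohomology*, Publ. Math. IHÉS 63 (1986).

[BK2] S. Bloch, K. Kato, *L-functions and Tamagawa numbers of motives*, Grothendieck Festschrift I (1990).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[Ca1] H. Carayol, *Sur la mauvaise réduction des courbes de Shimura*, Compositio Math. 59 (1986).

[Ca2] H. Carayol, *Sur les représentations ℓ-adiques associées aux formes modulaires de Hilbert*, Ann. Sci. ÉNS 19 (1986).

[Co] R. Coleman, *Hodge–Tate periods and p-adic abelian integrals*, Invent. Math. 78 (1984).

[CTR] J.-L. Colliot-Thélène, W. Raskind, *Groupe de Chow de codimension deux des variétés définies sur un corps de nombres*, Invent. Math. 105 (1991).

[DDT] H. Darmon, F. Diamond, R. Taylor, *Fermat's Last Theorem*, Current Developments in Mathematics (1995).

[DNS] M. Derickx, F. Najman, S. Siksek, *Elliptic curves over totally real cubic fields are modular*, Algebra Number Theory 14 (2020).

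[Fl] M. Flach, *A finiteness theorem for the symmetric square of an elliptic curve*, Invent. Math. 109 (1992).

[Ge] T. Geisser, *Motivic cohomology over Dedekind rings*, Math. Z. 248 (2004).

[Ja] F. Jarvis, *Mazur's principle for totally real fields of odd degree*, Compositio Math. 116 (1999).

[KLZ] G. Kings, D. Loeffler, S. L. Zerbes, *Rankin–Eisenstein classes for modular forms*, Amer. J. Math. 142 (2020).

[Ku] M. Kurihara, *A note on p-adic étale cohomology*, Proc. Japan Acad. Ser. A 63 (1987).

[La1] A. Langer, *Selmer groups and torsion zero cycles on the selfproduct of a semistable elliptic curve*, Doc. Math. 2 (1997).

[La2] A. Langer, *0-cycles on the elliptic modular surface of level 4*, Tôhoku Math. J. 50 (1998).

[LR] A. Langer, W. Raskind, *0-cycles on the self-product of a CM elliptic curve over Q*, J. reine angew. Math. 516 (1999).

[LS] A. Langer, S. Saito, *Torsion zero-cycles on the self-product of a modular elliptic curve*, Invent. Math. 125 (1996).

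[Mi] S. Mildenhall, *Cycles in a product of elliptic curves, and a group analogous to the class group*, Duke Math. J. 67 (1992).

[NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023).

[Ot] N. Otsubo, *Selmer groups and zero-cycles on the Fermat quartic surface*, J. reine angew. Math. 525 (2000).

[Qi] C. Qiu, *Faber–Pandharipande cycle, real multiplication and torsion points*, arXiv:2409.08989.

[Sa] P. Salberger, *Torsion cycles of codimension 2 and ℓ-adic realizations of motivic cohomology*, Séminaire de Théorie des Nombres, Paris 1991–92.

[Se] J.-P. Serre, *Abelian ℓ-adic representations and elliptic curves* (1968).

[SS] S. Saito, K. Sato, *A p-adic regulator map and finiteness results for arithmetic schemes*, arXiv:math/0612081.

[ST] J.-P. Serre, J. Tate, *Good reduction of abelian varieties*, Ann. of Math. 88 (1968).

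[Ta] J. Tate, *p-divisible groups*, Proc. Conf. Local Fields, Driebergen (1967).

[YZZ] X. Yuan, S.-W. Zhang, W. Zhang, *The Gross–Zagier formula on Shimura curves*, Ann. of Math. Studies 184 (2013).
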